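\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\leb}{\operatorname{Leb}}

\title{Exponentially mixing diffeomorphisms on every surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed connected surface, including the sphere, carries an area-preserving $C^{1+\alpha}$ diffeomorphism, isotopic to the identity, with exponential decay of correlations and exponential large deviations. On the flat torus we obtain a time-periodic incompressible velocity field of class $C^{1+\alpha}$ that mixes exponentially fast. The maps are compositions of steep zigzag shears whose corners are rounded so that the slope is a devil's staircase.
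\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the speed of mixing of area-preserving diffeomorphisms, and the question whether the topology of a surface can force that speed to be slow.

For Anosov diffeomorphisms, correlations of H\"older observables decay exponentially \cite{Bo}. Young \cite{Y1,Y2} extended this theory to non-uniformly hyperbolic systems and showed how slower rates arise. Polynomial bounds for diffeomorphisms were obtained by Alves and Pinheiro \cite{AP}, and then by Alves and Azevedo \cite{AA}, who also treated large deviations. In \cite{AA} the invariant manifolds may be weak, that is, contract only polynomially, as happens when an Anosov map is slowed down at a fixed point.

Slowing down is also the standard way to put chaotic area-preserving dynamics on a surface that has no Anosov map. Katok \cite{K} used it to construct Bernoulli diffeomorphisms on all surfaces, and Dolgopyat and Pesin \cite{DP} obtained hyperbolic Bernoulli diffeomorphisms in all higher dimensions. Pesin, Senti and Shahidi \cite{PSS} showed that every oriented surface has an area-preserving $C^{1+\alpha}$ diffeomorphism with polynomial decay of correlations; see also \cite{LM,V}. These examples have indifferent fixed points, which rule out exponential mixing for the area.

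Whether every manifold carries an exponentially mixing volume-preserving diffeomorphism is asked in \cite{PSS}, and the question is attributed to Dolgopyat and Pesin in \cite{O}. Ounesli \cite{O} gave examples that are homeomorphisms, and Jiang and Zhang \cite{JZ} constructed a smooth exponentially mixing flow on $\T^3$. On surfaces, Buzzi, Crovisier and Sarig \cite{BCS} proved a general theorem on exponential mixing, but for the measure of maximal entropy. In fluid mechanics the same problem appears as the search for time-periodic exponential mixers on $\T^2$. The examples of Myers Hill, Sturman and Wilson \cite{MSW} and of Elgindi, Liss and Mattingly \cite{ELM} are piecewise linear. To our knowledge, no exponentially mixing area-preserving diffeomorphism, even of class $C^1$, was known on the sphere, or in the isotopy class of the identity on any surface.

We construct such diffeomorphisms on all closed surfaces, in the class $C^{1+\alpha}$ of Pesin theory. So in this class neither weak invariant manifolds nor polynomial rates are imposed by topology. Our exponent $\alpha>0$ is small, and the method does not decide whether there are $C^2$ examples.

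We start from a piecewise linear hyperbolic homeomorphism made of shears with slopes $\pm L$. Rounding a corner makes the slope sweep an interval, and this creates tangencies. We round so that the slope is a devil's staircase. Almost everywhere the derivative then takes one of countably many values. The number of relevant matrix products grows at a rate independent of $L$, while the expansion is of order $L$. This leaves room to place the steps of the staircase away from all resonances, much as thin Cantor sets avoid each other in \cite{PT}.

Several other ideas are adapted from earlier work. The choice of the steps is a multiscale analysis in the spirit of \cite{FS}. Recurrence to the corners is controlled by excluding parameters, as in \cite{BC}, although our exclusion is a counting argument. Mixing is proved by an expansion in Fourier paths, as in \cite{RRW}, using anisotropic Sobolev norms that tolerate discontinuities, as in \cite{BG}.

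\subsection{Overview}
Section~\ref{s.results} defines shear structures and states the results. In Section~\ref{s.hyp} we choose the steps of the staircase, and in Section~\ref{s.rec} their lengths and the positions of the shears. Sections~\ref{s.decay} and~\ref{s.ld} treat correlations and large deviations. Section~\ref{s.ex} builds a shear structure on each surface and completes the proofs.

\section{Statement of results}\label{s.results}

\subsection{Shear structures}\label{s.structures}
A \emph{profile} of width $r$ is a convex function $\phi:\R\to\R$ such that $\phi(y)=|y|$ for $|y|\ge r$, and such that the maximal open intervals on which $\phi$ is affine have full measure. These intervals are the \emph{gaps}. The \emph{label} of a gap is the slope $a\in[-1,1]$ of $\phi$ on it.

Fix $\tau>0$. For $L\in2\tau\N$ put $T=2\tau/L$, and consider the zigzag that equals $L\dist(y,T\Z)$ on $[1,4]$ and vanishes elsewhere. It can be written as $\sum_\gamma\sigma_\gamma|y-\gamma|$, a sum over its corners $\gamma$. Given a profile of width less than $T/4$, set
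$$Z(y)=\sum_\gamma\sigma_\gamma\,\phi(y-\gamma).$$

Fix integers $p_0\ge1$ and $k_0\ge5p_0+10$, and let $\bar p=p_0k_0$. Divide the \emph{indices} $1,\dots,\bar p$ into $k_0$ consecutive \emph{groups} of size $p_0$. Let $s\in[0,1/2]^{\bar p}$ be a parameter. A \emph{branch} is a finite list of operations on $\R^2$, to be applied in order, of the following four kinds:
\begin{itemize}
\item area-preserving affine maps;
\item restrictions to half-planes;
\item \emph{gates} $(x,y)\mapsto(x+\sigma\phi(y),y)$;
\item \emph{twists} $(x,y)\mapsto(x+Z(y-s_\iota),y)$, whose indices $\iota$ increase along the list.
\end{itemize}
The affine maps, the half-planes and the coefficients of the gates do not depend on $L,\phi,s$.

Gates and twists are called \emph{sites}. Each site acts by
\begin{equation}\label{e.site}
(x,y)\mapsto\big(x+\sigma\phi(y-y^0)+\sigma'(y-y^0)+\mathrm{const},\,y\big).
\end{equation}
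For a gate, $y^0=\sigma'=0$. For a twist, $y^0=s_\iota+\gamma$, where $\gamma$ is the corner nearest to $y-s_\iota$. If $\gamma\in\{1,4\}$, then $(\sigma,\sigma')=(L/2,\pm L/2)$. Otherwise $(\sigma,\sigma')=(\pm L,0)$, and the twist is called \emph{inner}. When $y-y^0$ lies in the gap with label $a$, we say that the site has label $a$ and \emph{slope} $b=\sigma a+\sigma'$. A twist is \emph{strong} if it is inner or has nonzero slope.

A \emph{letter} is a branch together with a choice of $(\sigma,\sigma')$ for each twist and of a label for each site, such that every group contributes an inner twist. A letter does not record the corners $\gamma$. Hence the number of letters with labels $\pm1$ is independent of $L$.

Let $\|\cdot\|_*$ be the operator norm from $H^{1/8}(\R^2)$ to $H^{-1/8}(\R^2)$. A finite set of branches is a \emph{shear structure} if the following properties hold for all large $L$, all $s$ and all profiles of small enough width.

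\begin{itemize}
\item[(P$_1$)] \emph{Partition:} modulo null sets, the domains of the branches partition a set $\Omega$, and the branches define a bijection $f:\Omega\to\Omega$. The set $\Omega$ lies in a fixed ball, and $\|1_\Omega\|_{H^{1/8}}$ and $1/\leb(\Omega)$ are uniformly bounded.
\item[(P$_2$)] \emph{Covering:} in one iterate, each point meets an inner twist from every group.
\item[(P$_3$)] \emph{Transversality:} in any concatenation of letters with labels $\pm1$, the linear map leading from the exit of a strong site to the entrance of the next one does not preserve the horizontal direction.
\end{itemize}
On $L^2(\R^2)$ define $Ug=1_\Omega\cdot g\circ f^{-1}$ and $\Pi g=1_\Omega\int_\Omega g/\leb(\Omega)$.
\begin{itemize}
\item[(P$_4$)] \emph{Mixing in the limit:} let $\phi(y)=|y|$, and let $L\to\infty$ while $s$ converges. Then there is an operator $\bar U$ such that $U^n\to\bar U^n$ weakly for each $n\ge1$, and $\bar U^n\to\Pi$ weakly as $n\to\infty$.
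\end{itemize}

\subsection{Main results}
Let $M$ be a closed connected smooth surface, orientable or not, and let $\mu$ be a probability measure on $M$ with a smooth positive density.

\begin{maintheorem}\label{A}
There are $\alpha>0$ and a $C^{1+\alpha}$ diffeomorphism $f$ of $M$, preserving $\mu$ and isotopic to the identity, with the following property. For each $0<\eta\le1$ there are $C,c>0$ such that
$$\Big|\int(\varphi\circ f^n)\,\psi\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-cn}\|\varphi\|_{C^\eta}\|\psi\|_{C^\eta}$$
for all $\eta$-H\"older functions $\varphi,\psi$ and all $n\ge1$.
\end{maintheorem}

By \cite{DKR}, it follows that $(f,\mu)$ is Bernoulli and has nonzero Lyapunov exponents. Write $S_n\varphi=\sum_{i<n}\varphi\circ f^i$.

\begin{maintheorem}\label{B}
The diffeomorphism of Theorem~\ref{A} can be chosen so that, for every continuous $\varphi$ and every $\eps>0$, there are $C,c>0$ with
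$$\mu\Big\{\Big|\frac1nS_n\varphi-\int\varphi\,d\mu\Big|>\eps\Big\}\le Ce^{-cn}\qquad\text{for all }n\ge1.$$
\end{maintheorem}

Both theorems will be deduced from the next one.

\begin{theorem}\label{t.abstract}
For every shear structure there are $L$, $s$, $\alpha>0$ and a $C^{1+\alpha}$ profile such that:
\begin{enumerate}
\item $\|U^n-\Pi\|_*$ decays exponentially;
\item the conclusion of Theorem~\ref{B} holds for the normalized area on $\Omega$ and every continuous $\varphi:\R^2\to\R$.
\end{enumerate}
\end{theorem}

\subsection{An example}\label{s.torus}
Identify $\T^2$ with $\Omega=[2,3)^2$ and take $\tau=1$, $p_0=1$, $k_0=16$. Let $f=f_{16}\circ\dots\circ f_1$, where, modulo $1$,
$$f_\iota(x,y)=\begin{cases}(x+Z(y-s_\iota),\,y)&\text{for odd }\iota,\\ (x,\,y+Z(x-s_\iota))&\text{for even }\iota.\end{cases}$$
On $[3/2,3]$ the function $Z$ is the restriction of a $T$-periodic function, so these are shears of the torus. They lead to the following result.

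\begin{maintheorem}\label{C}
There are $\alpha,C,c>0$ and a divergence-free velocity field $V$ on $\T^2$, smooth and periodic in time and $C^{1+\alpha}$ in space, such that every mean-zero solution of $\partial_t\varrho+V\cdot\nabla\varrho=0$ satisfies
$$\|\varrho(t)\|_{H^{-1}}\le Ce^{-ct}\|\varrho(0)\|_{H^1}\qquad\text{for all }t\ge0.$$
\end{maintheorem}

\section{Hyperbolicity}\label{s.hyp}

Fix a shear structure. Unless stated otherwise, $C,c,C_0,C_1,\dots$ are positive constants that depend only on this structure, and not on $L$. We shall choose five large numbers in the following order: first $B$ and $K$, then $L$, then $m_0$ and $N$. All except $L$ are integers. Constants $C_L$ may depend on $L$, but not on $m_0$ or $N$.

\subsection{Words and Green functions}
A \emph{word} is a stretch of consecutive sites, numbered $p,\dots,q$, in a concatenation of letters. It need not be realized by an orbit. Let $E_i$ be the linear part of the operations between the sites $i$ and $i+1$, and put
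$$A_i=E_i\begin{pmatrix}1&b_i\\0&1\end{pmatrix}.$$
The \emph{type} of site $i$ consists of $E_i$, of $(\sigma,\sigma')$ and, for a twist, of its index $\iota_i$. There are at most $C$ types. Let $k(i,j)$ be the number of strong sites strictly between $i$ and $j$. Fix $d_0$ such that any $d_0-1$ consecutive sites include six inner twists. In particular $k(i,j)\ge(j-i)/d_0-1$.

Let $e_1=(1,0)$ and, for $i\le j$, let $D(i,j)$ be the second coordinate of $A_{j-1}\cdots A_ie_1$. It is affine in each label strictly between $i$ and $j$, it does not depend on the other labels, and
\begin{equation}\label{e.upper}
|D(i,j)|\le C^{j-i}L^{k(i,j)}.
\end{equation}
Consider the recursion with sources $\zeta_i$,
\begin{equation}\label{e.rec}
z_{i+1}=A_i(z_i+\zeta_ie_1),\qquad z_i=(x_i,y_i).
\end{equation}
The homogeneous solutions with $z_p=e_1$ and with $z_q=e_1$ have second coordinates $D(p,t)$ and $\pm D(t,q)$, and their determinant is $\pm D(p,q)$. So if $D(p,q)\ne0$, then $y_p$, $y_q$ and the sources may be prescribed freely, and
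\begin{equation}\label{e.green}
y_t=\frac{\pm D(t,q)y_p+D(p,t)y_q}{D(p,q)}+\sum_{p<i<q}G(t,i)\zeta_i,\qquad G(t,i)=\pm\frac{D(p,t\wedge i)\,D(t\vee i,q)}{D(p,q)}.
\end{equation}
The signs do not depend on the labels.

A pair $(t,\iota)$ is \emph{admissible} if $t-p\ge d_0$, $q-t\ge d_0$, and $\iota$ is the index of one of the first four inner twists after $t$. These four indices are distinct. Set
$$\kappa(t,\iota)=\sum_{i:\ \iota_i=\iota}G(t,i)\,b_i.$$
Up to sign, this will be the derivative of $y_t$ with respect to $s_\iota$.

\begin{lemma}\label{l.zero}
Let $L$ be large and let all labels be $\pm1$.
\begin{enumerate}
\item If $k(p,q)\ge2$, then $|D(p,q)|\ge C_0^{-(q-p)}L^{k(p,q)-2}$.
\item The linear part of a sequence of $n$ letters with $k$ strong sites has norm at least $C^{-n}L^k$.
\item For admissible $(t,\iota)$ we have $|\kappa(t,\iota)|\ge cL^{-5p_0-1}$.
\end{enumerate}
\end{lemma}

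\begin{proof}
Strong sites have slope $\pm L$. The linear maps along stretches without strong sites form a finite set independent of $L$. Suppose that $z=(x,y)$ enters a strong site with $|y|\ge c|z|$. It leaves with length comparable to $L|z|$ and direction within $O(1/L)$ of the horizontal. By (P$_3$), it satisfies $|y|\ge c|z|$ again at the next strong site, if $c$ is small and $L$ is large. This gives (2).

Consider the homogeneous solution with $z_p=e_1$. At the first strong site after $p$, either $|y|\ge c|z|$ or $y=0$. In the second case the twist does not change $z$, and $|y|\ge c|z|$ holds at the next strong site. So all strong sites after $p$, except possibly the first, multiply the length by a factor comparable to $L$. Let $k(p,t)\ge2$. Then $D(p,t)$ is the value of a nonzero linear form, taken from a finite set, on the vector leaving the last strong site before $t$. Whether or not this form vanishes on $e_1$, we get
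\begin{equation}\label{e.last}
|D(p,t)|\ge c|z_t|/L.
\end{equation}
This proves (1). It also gives
\begin{equation}\label{e.ratio}
|D(p,i)|\le C(C/L)^{k(i,t)-2}|D(p,t)|\qquad\text{for }p\le i\le t.
\end{equation}
The same estimates hold backwards in time for the solution $z'$ with $z_q'=e_1$.

For (3), let $i_*$ be the inner twist that defines $\iota$. There are at most $5p_0$ twists in $[t,i_*]$, and $k(i_*,q)\ge2$. Hence
$$|D(t,q)|\le|z_t'|\le CL^{5p_0+1}|D(i_*,q)|.$$
Together with $|D(p,q)|\le|z_t||z'_t|$ and \eqref{e.last}, this yields
$$|G(t,t)|\le CL^{5p_0+1}|G(t,i_*)|,\qquad|G(t,i_*)|\ge cL^{-5p_0-2}.$$
Two sites with index $\iota$ are separated by at least $k_0-1$ inner twists. Those to the left of $i_*$ therefore satisfy $i<t$ and $k(i,t)\ge k_0-5\ge5p_0+5$. By \eqref{e.ratio} and its backward version, the sum of $|G(t,i)|$ over the sites $i\ne i_*$ with index $\iota$ is $O(L^{-2})|G(t,i_*)|$. Thus $|\kappa(t,\iota)|\ge\frac L2|G(t,i_*)|$.
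\end{proof}

\subsection{Choice of the labels}
Put $\ell_j=B^{j+1}m_0$ for $j\ge-1$, and let $\cA_0=\{-1,1\}$. For $j\ge1$, divide $(-1,1)$ into $2^{\ell_{j-1}}$ equal intervals. We shall choose a set $\cA_j$ with one point in each of them, disjoint from the previous sets. From now on all labels belong to $\bigcup_j\cA_j$.

A label in $\cA_j$ has \emph{level} $j$. Its \emph{cost} is $\ell_j$ if $j\ge1$, and $0$ if $j=0$. The level of a word is the largest level of its labels, and its cost is the sum of their costs. Note that
\begin{equation}\label{e.count}
\sum_a e^{-\cost(a)}\le3.
\end{equation}
A word is \emph{sparse} if, for every interval $I$ of its sites and every $i\ge1$,
\begin{equation}\label{e.sparse}
\sum_{t\in I}\min\{\cost(a_t),\ell_i\}\le|I|+8d_0\ell_i.
\end{equation}
This property survives passing to a subword and lowering levels. In the next proposition the labels at $p$ and $q$ play no role and are ignored.

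\begin{proposition}\label{p.hyp}
If $B$, $L$ and $m_0$ are large, in this order, then the sets $\cA_j$ can be chosen so that every sparse word of level at most $j$ with $q-p\ge d_0$ has the following properties.
\begin{itemize}
\item[(a)] Every solution of \eqref{e.rec} satisfies
$$|y_t|\le e^{\ell_j}\Big(\max_i|\zeta_i|+e^{-6(t-p)}|y_p|+e^{-6(q-t)}|y_q|\Big).$$
\item[(b)] $|\kappa(t,\iota)|\ge e^{-\ell_j}$ for every admissible $(t,\iota)$.
\item[(c)] $|D(p,q)|\ge C_0^{-(q-p)}L^{k(p,q)-2}e^{-3\cost}$.
\end{itemize}
\end{proposition}

We need an elementary fact about polynomials.

\begin{lemma}\label{l.poly}
Let $R$ be a polynomial of degree at most $d$ in at most $d$ variables. Let the $a_i$ be independent and uniform in subintervals of $[-1,1]$ of length $\delta$. For $0<\eps\le1$, we have $|R(a)|\ge(\eps/3)^{d^2}|R(1,\dots,1)|$ outside an event of probability at most $2d^2\eps/\delta$.
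\end{lemma}

\begin{proof}
Assume that $R(1,\dots,1)\ne0$, and replace the ones by the $a_i$, one at a time. At each step we deal with a polynomial in one variable whose roots do not depend on the current $a_i$. Except with probability $2d\eps/\delta$, each root $z$ satisfies $|a_i-z|\ge\eps$, and then $|a_i-z|\ge\frac\eps3|1-z|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.hyp}]
We argue by induction on $j\ge0$. Put $m=\ell_{j-1}$. We take $m_0\ge d_0$ so large that each fixed power of $L$ occurring below is at most $e^m$.

\smallskip
\noindent\emph{Step 1: short words.} We claim that $\cA_j$ can be chosen so that all sparse words of level at most $j$ with $d_0\le q-p\le2m$ satisfy
\begin{equation}\label{e.short}
|D(p,q)|\ge e^{-C_1m}L^{k(p,q)},\qquad|\kappa(t,\iota)|\ge e^{-C_1m}\quad\text{for admissible }(t,\iota).
\end{equation}
Here $C_1$ is independent of $j$, $B$ and $L$. For $j=0$ this follows from Lemma~\ref{l.zero}.

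For $j\ge1$, choose the points of $\cA_j$ independently and uniformly in their intervals. By \eqref{e.sparse}, a word as above has at most $d=8d_0+1$ sites of level $j$. Replacing their labels by $1$ gives a sparse word of level at most $j-1$ and cost at most $Cm$, and lowers $k(p,q)$ by at most $d$. Now $D(p,q)$ and $\kappa(t,\iota)D(p,q)$ are polynomials of degree at most $d$ in the new labels. By (b) and (c) for $j-1$, both have modulus at least $e^{-Cm}L^{k(p,q)}$ at $(1,\dots,1)$.

There are at most $e^{Cm}$ of these polynomials. Indeed, the types can be chosen in $C^m$ ways. The old labels can be chosen in $e^{Cm}$ ways, by \eqref{e.count}. The positions and intervals of the new labels can be chosen in at most $(4m2^m)^d$ ways. Apply Lemma~\ref{l.poly} to all of them with $\eps=e^{-C'm}$ and $C'$ large. With positive probability no exception occurs, and then \eqref{e.short} follows, using \eqref{e.upper} for the second inequality.

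\smallskip
\noindent\emph{Step 2: proof of (a) and (b).} Consider a word of any length $q-p\ge d_0$. For $p<t<q$, apply \eqref{e.green} to the window $[p,q]\cap[t-m,t+m]$. By \eqref{e.upper} and \eqref{e.short}, the moduli of all coefficients add up to at most $e^{C_2m}$. If $t\pm m$ is an end of the window, then the coefficient of $y_{t\pm m}$ is at most $e^{C_2m}L^{1-m/d_0}$. We fix
\begin{equation}\label{e.B}
B\ge\max\{C_1+1,\ C_2+7,\ 24\bar p\}
\end{equation}
and take $L$ so large that this last coefficient is at most $\beta=e^{-(B+C_1+7)m}$.

Let $W_t$ be the bracket in (a). Then $W_{t\pm m}\le e^{6m}W_t$ and
$$|y_t|\le e^{(C_2+6)m}W_t+\beta\big(|y_{t-m}|+|y_{t+m}|\big),$$
where indices outside $(p,q)$ are omitted. Divide by $W_t+\delta$, take the maximum over $t$, and let $\delta\downarrow0$. This gives $|y_t|\le2e^{(C_2+6)m}W_t$, which implies (a). It also shows that $D(p,q)\ne0$, for otherwise $D(p,t)$ would vanish for all $t$, contrary to \eqref{e.short}.

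The number $\kappa(t,\iota)$ is the value $y_t$ of the solution with $y_p=y_q=0$ and sources $b_i$ at the twists of index $\iota$. By (a), this solution satisfies $|y_i|\le Le^{Bm}$. So $\kappa(t,\iota)$ differs from its value for the window by at most $2\beta Le^{Bm}\le\frac12e^{-C_1m}$. Now \eqref{e.short} gives (b).

\smallskip
\noindent\emph{Step 3: proof of (c).} For $j=0$ this is Lemma~\ref{l.zero}(1). For $j\ge1$ we use induction on the length, and we may assume that some site $t\in(p,q)$ has level $j$. If $q-p\le2m$, use \eqref{e.short}. Otherwise let $t'$ be the point of $[p+d_0,q-d_0]$ nearest to $t$. By (a) we have $|G(t',t')|\le e^{\ell_j}$, that is,
$$|D(p,q)|\ge e^{-\ell_j}|D(p,t')|\,|D(t',q)|.$$
If $t'=t$, apply (c) to both factors. If $t'\ne t$, then $t$ lies in a piece of length $d_0$. We apply \eqref{e.short} to that piece and (c) to the other. In both cases the cost of $t$ has not been used in the applications of (c), and the extra loss is at most $L^3e^{2\ell_j}\le e^{3\ell_j}$.
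\end{proof}

\begin{corollary}\label{c.norm}
The linear part of a sparse sequence of $n$ letters with $k$ strong sites has norm at least $C^{-n}L^ke^{-4\cost}$.
\end{corollary}

\begin{proof}
If the cost is zero, this is Lemma~\ref{l.zero}(2). Otherwise, append a bounded number of letters of level $0$, so that there are more than $d_0$ sites. Apply Proposition~\ref{p.hyp}(c) and divide by the norm of the appended part. The factor $L^4$ that is lost is at most $e^{\cost}$.
\end{proof}

\section{Recurrence}\label{s.rec}

In this section we define $\phi$, and we choose $s$ so that the words followed by orbits are sparse.

\subsection{The profile}
For $j\ge0$ put
$$n_j=N\ell_j,\qquad r_j=e^{-n_j}.$$
Give each label in $\cA_j$, $j\ge1$, the length $r_{j-1}/|\cA_j|$. The total length is at most $2r_0$. Let $\phi'$ be the generalized inverse of the pure jump function on $[-1,1]$ whose jump at each label is its length, extended by $-1$ on the left and $1$ on the right. It is continuous, because the labels are dense. Translate it and choose its primitive $\phi$ so that the two asymptotes of $\phi$ meet at the origin. Then $\phi$ is a profile of width $2r_0$, and its set of labels is $\bigcup_j\cA_j$.

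If $\phi'(y')-\phi'(y)>4\cdot2^{-\ell_{j-1}}$, then $[y,y']$ contains a gap of level $j$, and so $y'-y\ge e^{-(N+1)\ell_{j-1}}$. Taking the least such $j$, we see that
$$\phi\in C^{1+\alpha}\qquad\text{with}\qquad\alpha=\frac{\log2}{B(N+1)}.$$

The complement of the gaps of level at most $j$ consists of at most $e^{\ell_j}$ intervals, with total length at most $2r_j$. Let $Y_j$ be the set of their left ends. The \emph{$j$-truncation} of a label $a$ is the largest label $a'\le a$ of level at most $j$. If $a$ has level greater than $j$, then its gap lies within $2r_j$ of $Y_j$, and on this gap $\phi$ differs by at most $4r_j$ from the affine function that it equals on the gap of $a'$.

\subsection{Choice of the parameter}
For each $s$, almost every point has a two-sided orbit all of whose sites have labels. Only such orbits are considered below.

\begin{proposition}\label{p.rec}
Let $0<\eps\le1$. If $N$ and $m_0$ are large, depending on $L$ and $\eps$, then there is $s$ such that along every orbit
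\begin{equation}\label{e.S}
\sum_{t\in I}\min\{\cost(a_t),\ell_i\}\le\eps|I|+4d_0\ell_i
\end{equation}
for all intervals of sites $I$ and all $i\ge1$.
\end{proposition}

The difficulty is that each level may contribute a fixed multiple of $|I|$ to this sum. We show that, for most $s$, every visit to a high level makes the itinerary more compressible. Since an itinerary can be compressed only by a bounded amount per site, the contributions of all levels have a bounded sum.

A \emph{symbol} consists of the type and the label of a site, its corner $\gamma$ if it is a twist, and the translation part of the operations leading to the next site. There are at most $C_L$ symbols with a given label. A \emph{full word} is a word together with these additional data. It defines an affine recursion, obtained by replacing $\phi$ in \eqref{e.site} by the affine function of the label.

Consider a sparse full word of level at most $j$, and a site $t$ with $t-p\ge d_0$ and $q-t\ge d_0$. Prescribe either $y_p=y_q=0$, or values of $y_p-y_p^0$ and $y_q-y_q^0$ in $Y_j$. Let $\hat y(s)$ be the solution of the affine recursion, and put
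$$\Delta_t(s)=\dist\big(\hat y_t(s)-y_t^0,\,Y_j\big).$$
Probabilities refer to the uniform choice of $s$.

\begin{lemma}\label{l.hit}
The probability that $\Delta_t(s)\le2r_j^{1/2}$ is at most $e^{-2n_j/5}$.
\end{lemma}

\begin{proof}
Choose $\iota$ so that $(t,\iota)$ is admissible and none of $p,t,q$ is a twist of index $\iota$. The parameter $s_\iota$ then enters only through the sources $-b_is_\iota$ at the twists of index $\iota$. So $\hat y_t-y^0_t$ is affine in $s_\iota$, with slope $-\kappa(t,\iota)$. By Proposition~\ref{p.hyp}(b), the probability is at most $Ce^{2\ell_j}r_j^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.rec}]
\emph{Step 1: first exclusion.} By \eqref{e.count} and \eqref{e.sparse}, there are at most $\exp(C_Ln+8d_0\ell_j)$ sparse full words of level at most $j$ with $n$ sites. Let $0<\eta<1$ be small, depending only on $L$. By Lemma~\ref{l.hit}, outside an event of probability $e^{-n_j/5}$ we have
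\begin{equation}\label{e.first}
\Delta_t(s)>2r_j^{1/2}
\end{equation}
for all such words with at most $\eta n_j$ sites, all $t$ as above, and all boundary values in $Y_j$.

\smallskip
\noindent\emph{Step 2: second exclusion.} Take nested partitions $\mathcal Q_j$ of the parameter cube into at most $e^{2\bar pn_j}$ cubes of side at most $r_j$. Let $s^{(j)}$ be the center of the cube that contains $s$. A string of $n_j$ symbols is \emph{$j$-marked} if its $j$-truncation is a sparse full word and, with zero boundary values, $\Delta_t(s^{(j)})\le r_j^{1/2}$ for some $t$ in the middle third. By Proposition~\ref{p.hyp}(a),
\begin{equation}\label{e.lip}
|\Delta_t(s)-\Delta_t(s^{(j)})|\le CLe^{\ell_j}r_j\le\tfrac12r_j^{1/2}.
\end{equation}
So a given string is $j$-marked with probability at most $n_je^{-2n_j/5}\le e^{-n_j/3}$.

Let $\nu_{-1}$ be a probability on symbols that gives mass at least $C_L^{-1}e^{-\cost(a)}$ to each symbol with label $a$. For $j\ge0$, let $\tilde\nu_j$ be the product of copies of $\nu_{j-1}$ on strings of $n_j$ symbols, and set
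$$\nu_j=\tfrac12\tilde\nu_j+\tfrac12\tilde\nu_j(\,\cdot\mid j\text{-marked}).$$
If no string is $j$-marked, set $\nu_j=\tilde\nu_j$. The measure $\tilde\nu_0$ does not depend on $s$. For $j\ge1$, the measure $\tilde\nu_j$ depends only on the cube of $\mathcal Q_{j-1}$ containing $s$. Summing over these cubes and using \eqref{e.B}, we bound the expectation of $\tilde\nu_j(j\text{-marked})$ by $e^{2\bar pn_j/B}e^{-n_j/3}\le e^{-n_j/4}$. Hence, outside an event of probability $e^{-n_j/8}$,
\begin{equation}\label{e.second}
\tilde\nu_j(j\text{-marked})\le e^{-n_j/8}.
\end{equation}
The excluded probabilities add up to less than $1$. Fix $s$ satisfying \eqref{e.first} and \eqref{e.second} for all $j\ge0$.

Let $w$ be a string of $n_k$ symbols. For $j\le k$, cut it into blocks of length $n_j$, and let $M_j(w)$ be the number of $j$-marked blocks. We have $\nu_j\ge\frac12\tilde\nu_j$ everywhere, and $\nu_j\ge\frac12e^{n_j/8}\tilde\nu_j$ on $j$-marked strings. Therefore
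\begin{equation}\label{e.info}
1\ge\nu_k(w)\ge(2C_L)^{-n_k}e^{-\cost(w)}\exp\Big(\frac18\sum_{j\le k}n_jM_j(w)\Big).
\end{equation}

\smallskip
\noindent\emph{Step 3: orbits.} Fix an orbit. We prove \eqref{e.S} by induction on $i$. Let $0\le j<i$. The $j$-truncation of the itinerary is sparse, by the induction hypothesis if $j\geq1$ and trivially if $j=0$. The orbit solves the truncated recursion up to sources of size $CLr_j$, and its coordinates are bounded. Comparing it with $\hat y$ by means of Proposition~\ref{p.hyp}(a), we obtain two facts.

First, any interval of at most $\eta n_j$ sites contains at most $2d_0$ sites of level greater than $j$. Otherwise there are three such sites $p<t<q$ with $t-p\ge d_0$ and $q-t\ge d_0$. With the nearest boundary values in $Y_j$ we get $\Delta_t(s)\le CLe^{\ell_j}r_j$, contrary to \eqref{e.first}.

Second, a block of $n_j$ sites is $j$-marked if its middle third contains a site $t$ of level greater than $j$. Indeed, with zero boundary values,
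$$\Delta_t(s)\le Ce^{\ell_j}(Lr_j+e^{-2n_j})\le\tfrac12r_j^{1/2},$$
and \eqref{e.lip} applies.

Let $h_j$ be the number of sites of $I$ with level greater than $j$. The left side of \eqref{e.S} is at most $\sum_{j<i}\ell_{j+1}h_j$. By the first fact, the terms with $\eta n_j\ge|I|$ add up to at most $4d_0\ell_i$.

If other terms remain, let $k<i$ be the largest integer with $\eta n_k<|I|$. Cut the itinerary into blocks $w$ of length $n_k$, in each of the $n_k$ possible ways. The blocks meeting $I$ have total length at most $3|I|/\eta$. The $k$-truncation of a block has cost at most $2n_k$, and has the same $j$-marked sub-blocks for $j\le k$. So \eqref{e.info} gives
$$\sum_{j\le k}n_jM_j(w)\le C_Ln_k.$$
A given site lies in the middle third of its $n_j$-block for at least a quarter of the cuttings. By the first fact, an $n_j$-block contains at most $C_L$ sites of level greater than $j$. By the second fact, $h_j$ is then at most $C_L$ times the average, over the cuttings, of $\sum_{w\cap I\ne\emptyset}M_j(w)$. Since $\ell_{j+1}=Bn_j/N$, we conclude that
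$$\sum_{j\le k}\ell_{j+1}h_j\le\frac{C_LB}{N}|I|\le\eps|I|$$
when $N$ is large.
\end{proof}

We apply Proposition~\ref{p.rec} with $\eps$ so small that $\eps$ times the number of sites in any letter is at most $1/64$.

\section{Decay of correlations}\label{s.decay}

Here we prove part (1) of Theorem~\ref{t.abstract}. For a letter $\omega$, let $U_\omega$ be multiplication by the indicator of the set of points that follow $\omega$, followed by $U$. By (P$_1$) and (P$_2$), we have $U=\sum_\omega U_\omega$ strongly on $L^2$. Let $\sP$ be the Fourier projection onto the frequencies $|\xi|\le K$, and let $\sQ=1-\sP$. Then
\begin{equation}\label{e.P}
\|\sP\|_{H^{-1/8}\to H^{1/8}}\le CK^{1/4}.
\end{equation}
Since $H^{1/8}(\R^2)\subset L^{16/7}(\R^2)$, H\"older's inequality gives
\begin{equation}\label{e.sob}
\|g\mapsto U^n(hg)\|_*\le C\|h\|_{L^8(\Omega)}.
\end{equation}

\subsection{Anisotropic norms}
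For $u,v\in\R^2$ define
$$\|g\|_{u,v}^2=\int|\hat g(\xi)|^2\Big(\frac{1+|\xi\cdot u|}{1+|\xi\cdot v|}\Big)^{1/4}d\xi.$$
Push-forward by an area-preserving affine map with linear part $A$ is an isometry from $\|\cdot\|_{u,v}$ to $\|\cdot\|_{Au,Av}$. We use the theorem of Hunt, Muckenhoupt and Wheeden \cite{HMW}: the Hilbert transform, on $\R$ or on $\Z$, is bounded on $L^2$ with an $A_2$ weight, and the bound depends only on the $A_2$ constant.

\begin{lemma}\label{l.letter}
Let $\omega$ be a letter with linear part $A$ and $k$ strong sites. If $|u|\le L^{-k}$ and $|Av|\le L^{-k}$, then $\|U_\omega g\|_{Au,Av}\le C\|g\|_{u,v}$.
\end{lemma}

\begin{proof}
We treat the operations of $\omega$ one at a time, transporting $u$ and $v$ by their linear parts.

The functions $(1+|t|)^{\pm1/2}$ are $A_2$ weights on $\R$. The $A_2$ constant is unchanged by affine substitutions, and it is controlled under geometric means. So our weight is uniformly $A_2$ on every line. In frequency, the restriction to a half-plane is a combination of the identity and a modulated Hilbert transform along parallel lines. It is therefore bounded, uniformly in $u$ and $v$. Once its label is fixed, a gate or a twist that is not inner is an affine map restricted to a strip or a half-plane. So these operations are bounded too.

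For an inner twist with slope $b$, there is an interval $J=(y_1,y_2)$ of length at most $T$ such that the map is $(x,y)\mapsto(x+b(y-nT)+\mathrm{const},y)$ for $y\in J+nT$. Apart from an affine map and a restriction to a strip, its push-forward is
$$g\mapsto\sum_{n\in\Z}1_{J+nT}(y)\,g(x+bnT,y).$$
Fix the frequency $\xi_1$ dual to $x$. The operator becomes multiplication by
$$\sum_n1_{J+nT}(y)e^{i\xi_1bnT}=\sum_{l\in\Z}c_le^{i\vartheta_ly},\qquad\vartheta_l=\frac{2\pi(l+\delta)}T,\qquad c_l=\frac{e^{-i\vartheta_ly_1}-e^{-i\vartheta_ly_2}}{2\pi i(l+\delta)},$$
where $|\delta|\le1/2$ and $|c_0|\le1$. On each coset of $\frac{2\pi}T\Z$ in the variable $\xi_2$, this is convolution with $(c_l)$ followed by a shift by $\vartheta_0$.

Fewer than $k$ strong sites precede this twist, and fewer than $k$ follow it. So the second coordinates of the transported vectors $u$ and $v$ are at most $C/L$. Hence the weight changes by at most a factor $C(1+|l|)^{1/2}$ under a shift by $\vartheta_l$, and it is uniformly $A_2$ on each coset. The sequence $(c_l)$ is a combination of two modulated discrete Hilbert kernels and a term $O((1+|l|)^{-2})$. Each of the three defines a bounded operator.
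\end{proof}

\begin{lemma}\label{l.word}
Let $L\ge K$ and let $\omega_1\dots\omega_n$ be a sparse sequence of letters. Let $X_t\in\{1,\sQ\}$ for $1\le t<n$. Let $\nu$ be the number of $t$ such that $X_t=\sQ$ and both $\omega_t$ and $\omega_{t+1}$ have level $0$. Then
$$\|U_{\omega_n}X_{n-1}\cdots X_1U_{\omega_1}\|_*\le C^ne^{2\cost}K^{-\nu/8}.$$
\end{lemma}

\begin{proof}
Let $\omega_t$ have linear part $F_t$ and $k_t$ strong sites. Let $u_0$ and $v_0$ be unit vectors that are most expanded and most contracted by $F_n\cdots F_1$. Define unit vectors $u_t,v_t$ and numbers $0<\lambda_t,\lambda'_t\le C$ by
$$F_t(L^{-k_t}u_{t-1})=\lambda_tu_t,\qquad F_t(\lambda'_tv_{t-1})=L^{-k_t}v_t.$$
By Corollary~\ref{c.norm},
\begin{equation}\label{e.prod}
\prod_t\lambda_t=\prod_t\lambda'_t\ge C^{-n}e^{-4\cost}.
\end{equation}
By Lemma~\ref{l.letter}, $U_{\omega_t}$ is bounded from the norm with vectors $(L^{-k_t}u_{t-1},\lambda'_tv_{t-1})$ to the norm with vectors $(\lambda_tu_t,L^{-k_t}v_t)$. The first of these norms is dominated by that of $H^{1/8}$, and the second dominates that of $H^{-1/8}$.

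It remains to bound $X_t$ from the output norm of $\omega_t$ to the input norm of $\omega_{t+1}$. Put $\Lambda=\lambda_t\lambda'_{t+1}$. The eighth power of the norm of $X_t$ is at most the supremum, over the frequencies kept by $X_t$, of
\begin{equation}\label{e.junction}
\frac C\Lambda\cdot\frac{1+|\xi\cdot u_t|/L}{1+|\xi\cdot u_t|}\cdot\frac{1+|\xi\cdot v_t|/L}{1+|\xi\cdot v_t|}.
\end{equation}
This is always at most $C\Lambda^{-2}$. We claim that it is at most $CK^{-1}\Lambda^{-2}$ at the junctions counted by $\nu$.

The claim is clear if $\lambda_t$ or $\lambda'_{t+1}$ is less than $1/K$. Otherwise $|F_t^{-1}u_t|\le KL^{-k_t}$ and $|F_{t+1}v_t|\le KL^{-k_{t+1}}$. So $F_t$ maps the unit disc to within $KL^{-k_t}$ of the line $\R u_t$, and
$$\|F_{t+1}F_t\|\le CL^{k_t+k_{t+1}}\big(|\det(u_t,v_t)|+KL^{-2}\big).$$
Lemma~\ref{l.zero}(2) now gives $|\det(u_t,v_t)|\ge c$. For $|\xi|\ge K$, one of $|\xi\cdot u_t|$ and $|\xi\cdot v_t|$ is then at least $cK$, and the claim follows from \eqref{e.junction}. Multiplying these bounds and using \eqref{e.prod} proves the lemma.
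\end{proof}

\subsection{Excursions to high frequencies}

\begin{proposition}\label{p.exc}
There is $K$, independent of $L$, such that for large $L$, and then large $m_0$ and $N$, the operators $R_n=U(\sQ U)^{n-1}$ satisfy
$$\|R_n\|_*\le2K^{1/8}8^{-n}\qquad\text{for all }n\ge1.$$
\end{proposition}

\begin{proof}
We have $R_n=\sum_wR_w$, where $w=\omega_1\dots\omega_n$ and $R_w=U_{\omega_n}\sQ\cdots\sQ U_{\omega_1}$. By \eqref{e.count},
\begin{equation}\label{e.sum}
\sum_we^{-\cost(w)}\le C^n.
\end{equation}
The sequence $w$ need not be an itinerary. However, a product of operators $U_\omega$ without projections vanishes unless its letters are followed by an orbit, and then they satisfy \eqref{e.S}.

Suppose first that $\cost(w)\le n/32$. Call an interval of letters \emph{heavy} if its cost exceeds its number of letters, and let $J$ be the union of the heavy intervals. Passing to a subcover of multiplicity at most two shows that $|J|\le2\cost(w)\le n/16$. Letters outside $J$ have level $0$. A maximal interval of $J$, extended by one letter, is not heavy. So its cost is at most its number of sites.

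Write $\sQ=1-\sP$ at the junctions between two letters of $J$, and expand. This gives at most $2^n$ terms. Cut each term into pieces at the occurrences of $\sP$. In a nonzero term, the intersection of a piece with a maximal interval of $J$ satisfies \eqref{e.S}. An interval of sites in a piece contains some maximal intervals of $J$ entirely, and meets at most two others. Hence every piece is sparse. The values of $\nu$ for the pieces add up to at least $n-1-2|J|\ge7n/8-1$. By Lemma~\ref{l.word} and \eqref{e.P},
$$\|R_w\|_*\le C^nK^{n/64}K^{1/8-7n/64}.$$
By \eqref{e.sum} there are at most $C^n$ such $w$. We fix $K$ so that their total contribution is at most $K^{1/8}8^{-n}$.

Suppose now that $\cost(w)>n/32$. This time expand $\sQ=1-\sP$ at all junctions. Consider a nonzero piece $w'$ with $n'$ letters and level $j\ge1$. The points that follow it have area at most $CLr_{j-1}=CLe^{-N\ell_j/B}$. Moreover, $4d_0\ell_j\ge\cost(w')-n'/64$ by \eqref{e.S}. So \eqref{e.sob} bounds the norm of the piece by
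$$C\exp\big(-N'(\cost(w')-n'/64)\big),\qquad N'=\frac N{64Bd_0}.$$
This bound also holds for pieces of level $0$. Hence $\|R_w\|_*\le(CK^{1/4})^ne^{-N'\cost(w)/2}$. By \eqref{e.sum}, these $w$ contribute at most $(CK^{1/4})^ne^{-(N'/2-1)n/32}$, which is at most $8^{-n}$ for large $N$.
\end{proof}

\subsection{Conclusion}\label{s.concl}
The number $K$ is now fixed and is absorbed into the constants. Put
$$\beta_0=1,\qquad\beta_n=\|U^n-\Pi\|_*\quad(n\ge1),\qquad\Gamma_n=\sum_{i=0}^n2^{-i}\beta_{n-i}.$$

\begin{lemma}\label{l.sub}
There is $C_3$, independent of $L$, such that $\Gamma_{n+n'}\le C_3\Gamma_n\Gamma_{n'}$ for all $n,n'\ge1$.
\end{lemma}

\begin{proof}
In $U^{n+n'}$, insert $1=\sP+\sQ$ at the junctions $n,n-1,\dots$, stopping at the first $\sP$. Do the same at the junctions $n+1,n+2,\dots$. This gives
$$U^{n+n'}=\sum_{i=0}^n\sum_{j=1}^{n'}(U^{n'-j}\sP)\,R_{i+j}\,(\sP U^{n-i}),$$
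where a bracket with exponent $0$ stands for the identity. Multiply on both sides by $1-\Pi$, which is uniformly bounded on $H^{\pm1/8}$ by (P$_1$). Since $U\Pi=\Pi U=\Pi$, Proposition~\ref{p.exc} and \eqref{e.P} give
$$\beta_{n+n'}\le C\sum_{i,j}4^{-i-j}\beta_{n-i}\beta_{n'-j}\le C\Gamma_n\sum_{j}4^{-j}\beta_{n'-j}.$$
Apply this with $n'-l$ in place of $n'$ to get
$$\Gamma_{n+n'}=2^{-n'}\Gamma_n+\sum_{l<n'}2^{-l}\beta_{n+n'-l}\le\Gamma_{n'}\Gamma_n+C\Gamma_n\sum_{l+j\le n'}2^{-l}4^{-j}\beta_{n'-l-j}.$$
The last sum is at most $2\Gamma_{n'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.abstract}(1)]
For each large $L$, make the choices of Sections~\ref{s.hyp} and~\ref{s.rec}, with $Lr_0\to0$ as $L\to\infty$. Pass to a subsequence along which $s$ converges. For fixed $n$, the map $f^n$ and its domain agree with those for the profile $|y|$ outside a set of area at most $CnLr_0$. By (P$_4$), $U^n-\Pi$ converges weakly to $\bar U^n-\bar\Pi$, where $\bar\Pi$ is the projection $\Pi$ for the profile $|y|$.

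These operators are uniformly bounded on $L^2$ and act within a fixed ball. Since $H^{1/8}$ embeds compactly in $L^2$ of that ball, weak convergence implies convergence in $\|\cdot\|_*$. For the same reason $\|\bar U^n-\bar\Pi\|_*\to0$ as $n\to\infty$. We can therefore choose first $n$ and then $L$ so that $C_3\Gamma_n\le1/2$. By Lemma~\ref{l.sub}, $\Gamma_{n'+n}\le\Gamma_{n'}/2$ for all $n'$. So $\beta_{n'}\le\Gamma_{n'}$ decays exponentially.
\end{proof}

\section{Large deviations}\label{s.ld}

We prove part (2) of Theorem~\ref{t.abstract} for the map just obtained. By uniform approximation on $\Omega$, we may assume that $\varphi$ is smooth and compactly supported, and that $\int_\Omega\varphi=0$. It suffices to treat upper deviations. Put $U_\theta g=U(e^{\theta\varphi}g)$.

When $|u|,|v|\le C$, translation by $\zeta$ in frequency has norm at most $(1+C|\zeta|)^{1/4}$ for $\|\cdot\|_{u,v}$. So for small $\theta>0$, multiplication by $e^{\theta\varphi}$ has norm at most $2$ for all these norms, and also $e^{\theta\varphi}\le2$. The proof of Proposition~\ref{p.exc} then applies to $U_\theta$, with $4^{-n}$ in place of $8^{-n}$.

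Define $\Gamma_n(\theta)$ as in Subsection~\ref{s.concl}, using $\|U_\theta^n\|_*$ in place of $\beta_n$ for $n\ge1$. The proof of Lemma~\ref{l.sub}, without the factors $1-\Pi$, gives
$$\Gamma_{n+n'}(\theta)\le C_3\Gamma_n(\theta)\Gamma_{n'}(\theta).$$
By \eqref{e.sob}, we have $\|U_\theta^i\|_*\le C\|e^{\theta S_i\varphi}\|_{L^8(\Omega)}$. Fix $A>0$ and take $\theta=A/n$. By the ergodic theorem, $\max_{i\le n}|S_i\varphi|/n\to0$ almost everywhere and boundedly. Hence $\Gamma_n(A/n)\le C_4$ for large $n$, with $C_4$ independent of $A$. Fix such an $n$. For all $k\ge1$,
$$\leb\{z\in\Omega:S_{kn}\varphi(z)>\eps kn\}\le e^{-\eps Ak}\int_\Omega U_\theta^{kn}1_\Omega\le C\big(C_3C_4e^{-\eps A}\big)^k.$$
This decays exponentially if $A$ is large. Times that are not multiples of $n$ change the Birkhoff sum by a bounded amount, so the proof is complete.\qed

\section{The examples}\label{s.ex}

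\subsection{An atlas}
Triangulate $M$ by equilateral triangles with a large side $10\rho$. The total area is irrelevant, since it can be normalized at the end. The resulting metric is flat away from the vertices. Map the star of each vertex onto a regular polygon of the same area, affinely on each triangle. In flat coordinates in which an edge is $\{y=0\}$, this map has the form $E(x+\sigma|y|,y)$, with $E$ affine and area-preserving.

Let $\phi$ be a profile of small width $r$. On the annulus $\rho<d<3\rho$ around each vertex, replace $|y|$ by $\phi(y)$ in these formulas. This changes the map by a small shear in a thin strip along each edge, so it is still an embedding. Remove the discs $d\le\rho$ from $M$, and use these embeddings to glue in planar discs. We obtain a surface $M_\phi$ homeomorphic to $M$. Its changes of chart preserve area, and locally they are compositions of affine maps and at most one gate.

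\begin{lemma}\label{l.smooth}
If $\phi\in C^{1+\alpha}$, then there is a $C^{1+\alpha}$ diffeomorphism $M_\phi\to M$ that takes the normalized area to $\mu$.
\end{lemma}

\begin{proof}
Choose a smooth function $\phi_*$, equal to $|y|$ for $|y|\ge r$, with $|\phi-\phi_*|\le Cr$ and $\int(\phi-\phi_*)=0$. The same gluing defines a smooth surface $M_{\phi_*}$. By the classification of surfaces and Moser's theorem \cite{Mo}, it is smoothly isomorphic to $(M,\mu)$ once its area is normalized.

We map $M_\phi$ to $M_{\phi_*}$ by the identity on the flat part away from the vertices, and by the identity on the middle of each planar disc. Along each edge we must interpolate between the identity and $(x,y)\mapsto(x+\Phi'(y),y)$, where $\Phi(y)=\sigma\int_{-\infty}^y(\phi-\phi_*)$. The function $\Phi$ is $C^{2+\alpha}$, it is supported in $[-r,r]$, and $|\Phi'|\le Cr$. For a smooth cutoff $\chi$, the equations
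$$X=x+\chi(x)\Phi'(Y),\qquad y=Y+\chi'(x)\Phi(Y)$$
define a $C^{1+\alpha}$ diffeomorphism $(x,y)\mapsto(X,Y)$ which does this. It preserves area because it has the generating function $xY+\chi(x)\Phi(Y)$.
\end{proof}

\subsection{The maps}
For large $\rho$ we can choose charts $\psi_1,\dots,\psi_{p_0}$, each a flat chart or a translate of one of the planar discs, with two properties.
\begin{itemize}
\item The image of each $\psi_i$ contains $[-6,6]^2$, and the annuli $\psi_i^{-1}\{2<|z|<5/2\}$ cover $M_\phi$.
\item If two of the squares $\Sigma_i=\psi_i^{-1}[-5,5]^2$ meet, then the change of chart is given on all of $[-5,5]^2$ by one composition of affine maps and at most one gate.
\end{itemize}
Indeed, choose them for the profile $|y|$ by the Lebesgue number lemma, with the second property for slightly larger squares. They then serve for all profiles of small width.

Let $k_0=5p_0+10$. To each index $\iota\le\bar p$ we attach the chart $\psi_i$ with $i\equiv\iota\bmod p_0$, followed by a rotation through an angle $\theta_\iota$. In these coordinates put $H(x,y)=\phi(x)+\phi(y)$. Let $f_\iota$ move each point along its level curve of $H$, by the Hamiltonian flow $\Theta_\iota^t$ of $H$, for the time $Z(H-s_\iota)$. This map is supported in an annulus inside $\Sigma_i$.

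In the region $y>r$, the map $\Psi(x,y)=(x,y+\phi(x))=(x,H)$ conjugates the flow to the translation in $x$. So, for small $\tau$, on a neighborhood of the sector $y\ge|x|$ we have
\begin{equation}\label{e.local}
f_\iota=\Psi^{-1}\circ\big(x+Z(y-s_\iota),y\big)\circ\Psi.
\end{equation}
Similar formulas hold on the other three sectors. Up to linear changes of coordinates, $\Psi$ and $\Psi^{-1}$ are gates. Thus $f_\iota$ preserves area, and it is a $C^{1+\alpha}$ diffeomorphism when $\phi\in C^{1+\alpha}$. Replacing $Z$ by $tZ$ gives an isotopy to the identity. Put $f=f_{\bar p}\circ\dots\circ f_1$.

\smallskip
\noindent\emph{Property (P$_1$).} Let $\Omega$ be the union of the sets $\psi_i(\Sigma_i\setminus\bigcup_{i'<i}\Sigma_{i'})$, translated far apart in $\R^2$. Its boundary has uniformly bounded length, so $1_\Omega$ is bounded in $BV\cap L^\infty\subset H^{1/8}$. To decide whether a point of one square lies in another, we change chart, test four linear inequalities, and change back. To evaluate $f$, we first test that the point is in $\Omega$. For each $\iota$ we decide whether it lies in the relevant square and, if it does, we pass to the rotated chart, find the sector, apply \eqref{e.local} and rotate back. Finally we pass to the first square that contains the image. The possible outcomes of these tests are the branches.

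\smallskip
\noindent\emph{Property (P$_2$).} Each $f_\iota$ moves points by at most $C\tau$. At the start of a group, a point lies in one of the annuli $2<|z|<5/2$. If $\tau$ is small, it satisfies $1.4<H-s_\iota<3.7$ when the turn of that chart comes, whatever the angles are. That twist is inner.

\smallskip
\noindent\emph{Property (P$_3$).} The linear map from a strong site of index $\iota$ to the next strong site contains the rotation through $-\theta_\iota$ exactly once, and its other factors do not involve $\theta_\iota$. So it preserves the horizontal direction only for a null set of angles. There are finitely many such maps, and they do not depend on $L$. We fix angles that avoid these null sets and are pairwise distinct modulo $\pi/2$.

\smallskip
For the example of Subsection~\ref{s.torus}, the branches record the integer translations that bring the point back to $\Omega$. All twists are inner, and consecutive ones are perpendicular. So (P$_1$)--(P$_3$) hold.

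\subsection{Mixing in the limit}
We verify (P$_4$) in both cases, so let $\phi(y)=|y|$. The \emph{tube} of $f_\iota$ is the set $\{1<H-s_\iota<4\}$, and we extend $\Theta_\iota^t$ by the identity outside it. On the torus the tube is the whole surface and $\Theta_\iota^t$ is a translation. Let
$$\bar U_\iota g=\frac1\tau\int_0^\tau g\circ\Theta_\iota^{-t}\,dt,\qquad\bar U=\bar U_{\bar p}\cdots\bar U_1,$$
with the limiting value of $s$.

Read indices modulo $\bar p$, and put $F_n=f_n\circ\dots\circ f_1$. We claim that for fixed $n\ge0$ and continuous $g,h$,
\begin{equation}\label{e.avg}
\int(g\circ F_n^{-1})\,(h\circ f_{n+1})-\int(g\circ F_n^{-1})\,\bar U_{n+1}^*h\longrightarrow0\qquad\text{as }L\to\infty.
\end{equation}
By induction on $n$, this gives $g\circ F_n^{-1}\to\bar U_n\cdots\bar U_1g$ weakly, which is the first half of (P$_4$).

Choose a vector $e$ whose image at the first strong site of any letter with labels $\pm1$ is not horizontal. By the proof of Lemma~\ref{l.zero}, its images are uniformly transverse to the horizontal at each strong site, and are stretched there by a factor comparable to $L$. In the coordinates of the twist $n+1$, divide its tube into the convex polygons on which all earlier tests, corners and labels are constant. Foliate each polygon by segments parallel to the image of $e$, and cut these into pieces of height $T$.

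Consider a point that is left over. At some operation it was within $C/L$ of one of a bounded number of lines, or, at an earlier strong site, within $C/L^2$ of one of $O(L)$ lines. So these points have area $O(1/L)$. On each piece of height $T$, the function $g\circ F_n^{-1}$ is constant up to $o(1)$, while $Z$ is uniformly distributed in $[0,\tau]$. This proves \eqref{e.avg}.

For the second half, suppose that $\|\bar Ug\|_2=\|g\|_2$. By strict convexity of the norm, $g$ is invariant under all the flows $\Theta_\iota$. Every point lies in two tubes whose flows are transverse away from finitely many segments, and each of these segments is crossed by one of the flows. So $g$ is locally constant, and hence constant.

Now let $g$ have mean zero. The norms $\|\bar U^ng\|_2$ decrease, so
$$\|(1-\bar U^*\bar U)^{1/2}\bar U^ng\|_2^2=\|\bar U^ng\|_2^2-\|\bar U^{n+1}g\|_2^2\longrightarrow0.$$
Any weak limit point $g_\infty$ of $\bar U^ng$ therefore satisfies $\|\bar Ug_\infty\|_2=\|g_\infty\|_2$. It is constant with mean zero, so it vanishes. This proves (P$_4$).

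\subsection{Proofs of Theorems~\ref{A}, \ref{B} and~\ref{C}}
Apply Theorem~\ref{t.abstract} to the shear structure on $M_\phi$, and transport $f$ to $M$ by Lemma~\ref{l.smooth}. A Lipschitz function on $M$, read on $\Omega$ and extended by zero, belongs to $BV\cap L^\infty$. Its $H^{1/8}$ norm is at most a constant times its Lipschitz norm. This gives Theorem~\ref{A} for $\eta=1$, say with rate $e^{-cn}$. The general case follows by smoothing $\varphi$ and $\psi$ at the scale $e^{-cn/4}$. A continuous function on $M$, read on $\Omega$, extends continuously to $\R^2$, and this gives Theorem~\ref{B}.

Finally, apply Theorem~\ref{t.abstract} to the example on the torus. Each $f_\iota$ is the time-one map of a divergence-free $C^{1+\alpha}$ shear field $V_\iota$. Let $V=\sum_\iota\chi_\iota(t)V_\iota$, where $\chi_\iota$ is smooth and $1$-periodic, is supported in $(\frac{\iota-1}{16},\frac\iota{16})$ modulo $1$, and has integral $1$ over a period. The time-one map of $V$ is $f$. Extension by zero is bounded from $H^1(\T^2)$ to $H^{1/8}(\R^2)$, so the estimate of Theorem~\ref{C} holds at integer times. It holds at all times because the flow acts boundedly on $H^{-1}$ during one period.\qed

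\end{document}
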